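# K₁ of every K3 surface and zero-cycles on every p-adic surface

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove two conjectures on algebraic cycles over local fields. The first is Beilinson's Hodge-𝒟-conjecture for $CH^2(X,1)$ of every projective K3 surface and every abelian surface. The second is Colliot-Thélène's conjecture that, over a $p$-adic field, the Albanese kernel is the direct sum of a finite group and a divisible group. We prove it for all surfaces, and in every dimension for varieties with a regular projective model. For such varieties we also show that $CH_0$ is generated by points of bounded degree.

## 1. Introduction

Müller-Stach and Saito [MSS] ask which surfaces carry indecomposable classes in $K_1$ and $K_2$. Their vanishing results, like those of [MS], show that such classes are scarce on very general surfaces of high degree in $\mathbb P^3$. This scarcity defeats two natural conjectures. Over $\mathbb C$, the real regulator on $K_1$ need not be surjective [MS]. Over a $p$-adic field, the torsion of $CH_0$ need not be finite [AS]. In each setting we prove a positive statement that was expected to survive.

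### 1.1. The real regulator

Let $X$ be a smooth projective surface over an algebraically closed field $k\subset\mathbb C$. A class in $CH^2(X,1)$ is given by morphisms $\nu_i:C_i\to X$ from smooth projective curves and functions $f_i\in k(C_i)^*$ with $\sum\nu_{i*}\operatorname{div}f_i=0$. Up to a nonzero constant, the real regulator
$$r:CH^2(X,1)\otimes\mathbb R\longrightarrow H^{1,1}(X_{\mathbb C},\mathbb R)$$
is defined by its pairing with closed real $(1,1)$-forms:
$$\langle r(\xi),\omega\rangle=\sum_i\int_{C_i}\log|f_i|\;\nu_i^*\omega .$$

Beilinson's Hodge-𝒟-conjecture [Be] asserts that $r$ is surjective. It fails for very general surfaces of degree at least 5 in $\mathbb P^3$ [MS]. Chen and Lewis [CL] proved it for *general* K3 and abelian surfaces, that is, outside a proper real-analytic subset of moduli. Their degeneration argument does not decide the question for a given surface.

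**Theorem A.** *The map $r$ is surjective for every K3 surface and every abelian surface over $k$. It is also surjective for every non-isotrivial elliptic surface over $\mathbb P^1$ with a zero section and positive Mordell–Weil rank.*

In these cases the indecomposable part of $CH^2(X,1)$ has rank at least $h^{1,1}-\rho(X)$. The case $k=\overline{\mathbb Q}$ is included. In particular, the conjecture holds for *all* smooth surfaces in $\mathbb P^3$ of degree at most 4, and this bound is sharp.

### 1.2. Zero-cycles over p-adic fields

Let $K/\mathbb Q_p$ be finite, and let $X/K$ be smooth, projective and geometrically connected. Write $A_0(X)\subset CH_0(X)$ for the classes of degree zero, and put
$$T(X)=\ker\big(A_0(X)\to \operatorname{Alb}_X(K)\big).$$
Colliot-Thélène's conjecture ([CT1, 1.4]; see also [RS, 3.5.4]) says that $T(X)$ is the direct sum of a finite group and a divisible group.

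Saito and Sato [SS] proved the prime-to-$p$ part when $X$ has a regular projective model whose reduced special fibre has simple normal crossings. Alterations extend this to all $X$ [CT2]. The $p$-part has been known only for special classes. These include surfaces with $p_g=0$ not of general type, products of curves whose Jacobians have ordinary or multiplicative reduction [RS], and surfaces dominated by such products [GR]. To my knowledge it was open even for a product of two elliptic curves with supersingular reduction.

By a *regular model* of $X$ we mean a regular scheme, projective and flat over $\mathcal O_K$, with generic fibre $X$.

**Theorem B.** *For every $X$ as above, $T(X)=D\oplus F$ with $D$ divisible and $F$ of finite exponent. The group $F$ is finite if $\dim X=2$, or if $X$ has a regular model.*

**Theorem C.** *If $X$ has a regular model, then $CH_0(X)$ is generated by closed points of bounded degree.*

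**Corollary D.** *Suppose that $X$ is a surface or has a regular model. Then*
$$CH_0(X)\cong\mathbb Z\oplus\mathbb Z_p^{\,[K:\mathbb Q_p]\dim \operatorname{Alb}_X}\oplus(\text{finite})\oplus(\text{divisible}).$$
*In particular $CH_0(X)/n$ is finite for every $n\geq1$. If $X$ is moreover geometrically rationally connected, then $A_0(X)$ is finite.*

There is no restriction on $p$ or on the ramification of $K$. By [AS], the group $D$ can have infinite torsion. In dimension at least 3 without a regular model, we obtain only finite exponent. Resolution of singularities in mixed characteristic would remove this restriction.

### 1.3. Method

The proofs of Theorems A and B are logically independent, but share a plan. A linear functional on cycles is explicit on each curve, as a potential or as an abelian integral. We move the curve in a family and deduce that the functional comes from a global object on $X$.

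Rational curves were used to construct higher cycles on K3 surfaces in [CL]. The reduction from degree $n$ to degree $O(\log n)$ in §3 adapts an idea that Deligne used for Frobenius traces over finite fields [De]. For rationally connected varieties, the link between bounded generation and finiteness appears in [CT3]. Section 4 is in the spirit of the classical converse to Abel's theorem.

We use Bertini's theorem in the following form. In characteristic zero, a finite curvilinear subscheme of a smooth projective variety lies on a smooth complete intersection of any prescribed positive dimension.

## 2. Proof of Theorem A

**Proposition 2.1.** *Let $S$ be a smooth projective surface over $k$ with a non-isotrivial elliptic fibration $f:S\to B$, a zero section $P_0$, and a section $P$ of infinite order. Let $\mu:S\to X$ be a surjective morphism such that $\mu(P_0)$ and $\mu(P)$ are rational curves. Then $r$ is surjective for $X$.*

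Let $B^\circ$ be the Zariski open set where the fibre $E_t$ is smooth, $j\ne0,1728$ and $dj\neq0$. Put $S^\circ=f^{-1}(B^\circ)$. Over a small disc in $B^\circ(\mathbb C)$ the fibres are $\mathbb C/(\mathbb Z+\mathbb Z\tau)$, and $\tau$ is a coordinate on the disc. Write the fibre coordinate as $z=x+\tau y$ with $x,y$ real. The section $P$ is given by a holomorphic function $z=\lambda(\tau)$.

**Lemma 2.2.** *No nonzero polynomial of degree at most 2 vanishes identically on $(\tau,\lambda(\tau))$.*

*Proof.* The point $(1:\tau:\lambda)\in\mathbb P^2$ consists of two periods and an elliptic logarithm of $P$. Its monodromy group $G\subset SL_2(\mathbb Z)\ltimes\mathbb Z^2$ acts linearly and fixes $e=(0:0:1)$. Since $j$ is nonconstant, the image of $G$ in $SL_2(\mathbb Z)$ has finite index. Thus $G$ has no finite orbit on the set of lines through $e$.

The Zariski closure $Q$ of the germ $(1:\tau:\lambda)$ is irreducible and $G$-stable. It is not a smooth conic, because the one or two tangents to $Q$ through $e$ would be permuted by $G$.

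If $Q$ is a line, then $\lambda=\alpha+\beta\tau$ for constants $\alpha,\beta$. Stability under $G$ is a system of linear equations for $(\alpha,\beta)$ with rational coefficients. It has at most one solution, since a subgroup of finite index in $SL_2(\mathbb Z)$ has no nonzero invariant vector. Hence $\alpha,\beta\in\mathbb Q$ and $P$ is torsion, a contradiction. ∎

The form $\theta=dx+\tau\,dy=dz-y\,d\tau$ has type $(1,0)$. Direct calculation gives
$$P^*\theta=w\,d\tau,\qquad w=\lambda'-\frac{\lambda-\bar\lambda}{\tau-\bar\tau},\qquad \frac{\partial w}{\partial\bar\tau}=\frac{\bar w}{\tau-\bar\tau}.\tag{1}$$
If $w$ vanished on an open set, then $\lambda'$ would be real there, hence constant, contradicting Lemma 2.2. So $w\ne0$ on a dense open set. On that set $P^*(dx\wedge dy)\neq0$, so $(x,y)\circ P$ is a local diffeomorphism. Therefore
$$\Sigma=\{t\in B^\circ(\mathbb C): P(t)\text{ is torsion in }E_t\}$$
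is dense in $B^\circ(\mathbb C)$. Since $P$ has infinite order, $\Sigma\subset B(k)$.

*Proof of Proposition 2.1.* Let $\omega$ be a smooth closed real $(1,1)$-form on $X_{\mathbb C}$ that annihilates the image of $r$. We show that $[\omega]=0$.

**Step 1: potentials.** Taking constant functions $f_i$ shows that $[\omega]\perp NS(X)$. Hence on every smooth projective curve $\nu:C\to X_{\mathbb C}$ we can write $\nu^*\omega=dd^c\phi_C$, with $\phi_C$ smooth, real and unique up to a constant. Normalize $dd^c$ so that $dd^c\log|h|=\delta_{\operatorname{div}h}$. Then
$$\int_C\log|h|\,\nu^*\omega=\phi_C(\operatorname{div}h).$$

The maps $\mu P$ and $\mu P_0$ factor through the normalizations of their images, which are copies of $\mathbb P^1$. Let $\phi_P$ and $\phi_0$ be the pullbacks to $B$ of potentials on these two copies. Define $\Phi$ on $S^\circ$ to be, on each $E_t$, the potential whose value at $P_0(t)$ is $\phi_0(t)$. Solving the fibrewise Laplace equation by Fourier series shows that $\Phi$ is smooth. Put
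$$H(t)=\Phi(P(t))-\phi_P(t).$$

Let $t,t'\in\Sigma$, and let $n\geq1$ kill both $P(t)$ and $P(t')$. The four divisors
$$n(P(t)-P_0(t)),\quad n(P_0(t')-P(t')),\quad n(P(t')-P(t)),\quad n(P_0(t)-P_0(t'))$$
are principal on $E_t$, on $E_{t'}$, and on the two copies of $\mathbb P^1$ respectively. Their images in $X$ add up to zero. They therefore define a class in $CH^2(X,1)$, and its pairing with $\omega$ is $n(H(t)-H(t'))$. So $H$ is constant on $\Sigma$, and by density it is constant on $B^\circ$.

Consequently the closed real $(1,1)$-form
$$\Omega=\mu^*\omega-dd^c\Phi$$
on $S^\circ$ restricts to zero on every fibre, on $P_0$, and on $P$.

**Step 2: the shape of $\Omega$.** Since $\Omega$ vanishes on the fibres, over a disc we can write
$$\Omega=a\,d\tau\wedge\bar\theta+\bar a\,d\bar\tau\wedge\theta+ic\,d\tau\wedge d\bar\tau .$$
We have $d\theta=d\tau\wedge dy$ and $dy=(\theta-\bar\theta)/(\tau-\bar\tau)$. The coefficient of $d\tau\wedge\theta\wedge\bar\theta$ in $d\Omega=0$ shows that $a$ is antiholomorphic on each fibre, hence constant on it. The terms containing $d\tau\wedge d\bar\tau$ give, on each fibre,
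$$-a_{\bar\tau}\,\bar\theta+\bar a_\tau\,\theta+(\bar a-a)\,dy+i\,dc=0 .$$
Thus $dc$ is both exact and translation invariant on the fibre, so it is zero there. Since $P_0^*\Omega=0$, we get $c=0$.

The coefficient of $\bar\theta$ now gives $a_{\bar\tau}=(a-\bar a)/(\tau-\bar\tau)$. Setting $b=(\tau-\bar\tau)a$, we obtain
$$\frac{\partial b}{\partial\bar\tau}=\frac{\bar b}{\tau-\bar\tau},\qquad 0=P^*\Omega=\frac{b\bar w+\bar bw}{\tau-\bar\tau}\,d\tau\wedge d\bar\tau .\tag{2}$$

**Step 3: $b=0$.** Suppose not, and shrink to a disc on which $bw$ has no zeros. By (1) and (2), the product $bw$ is holomorphic and the quotient $b/w$ is purely imaginary. So $w^2$ is a real multiple of the holomorphic function $ibw$. Choosing $h$ with $h^{-2}=\pm ibw$, we obtain a nowhere vanishing holomorphic function $h$ such that $hw$ is real.

Consider the holomorphic vectors
$$v=(1,\tau,\lambda),\qquad \ell=h\cdot(\tau\lambda'-\lambda,\,-\lambda',\,1).$$
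They satisfy $\ell\cdot v=0$. The equation $hw=\overline{hw}$, multiplied by $\tau-\bar\tau$, says that
$$\ell(\tau)\cdot\overline{v(\sigma)}+\overline{\ell(\sigma)}\cdot v(\tau)=0\tag{3}$$
when $\sigma=\tau$. The left side is holomorphic in $\tau$ and antiholomorphic in $\sigma$, so (3) holds for all $\tau$ and $\sigma$.

By Lemma 2.2, there are three values of $\sigma$ for which the $v(\sigma)$ form a basis. Then (3) gives $\ell=Mv$ for a constant $3\times3$ matrix $M$. Hence $v\cdot Mv=0$, and Lemma 2.2 forces $M$ to be skew-symmetric, and so singular. The entries of $\ell$ are therefore linearly dependent:
$$\alpha(\tau\lambda'-\lambda)-\beta\lambda'+\gamma=0,\qquad(\alpha,\beta,\gamma)\ne0 .$$
Differentiating gives $(\alpha\tau-\beta)\lambda''=0$. Since $\lambda''\not\equiv0$, we get $\alpha=\beta=0$ and then $\gamma=0$, a contradiction.

**Step 4: conclusion.** We have shown that $\Omega=0$. So $\mu^*[\omega]$ vanishes in $H^2(S^\circ,\mathbb R)$ and is a real combination of classes of fibre components. Applying $\mu_*$ gives $[\omega]\in NS(X)_{\mathbb R}$. Since also $[\omega]\perp NS(X)$, we conclude that $[\omega]=0$. ∎

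*Proof of Theorem A.* For an elliptic surface, apply Proposition 2.1 with $S=X$.

Let $X$ be a K3 surface. We use three published results.

1. $X$ contains infinitely many rational curves [CGL, Theorem A].
2. $X$ contains a non-isotrivial family of integral curves of geometric genus one [CG, Theorem A].
3. The gonality of the modular curve $X_1(n)$ tends to infinity with $n$ [Ab].

By (2) there are a non-isotrivial genus one fibration $S\to B$ and a surjection $\mu:S\to X$ that maps the general fibre birationally onto its image. For all but finitely many rational curves $R\subset X$, there is an irreducible curve $Z_R\subset S$ dominating both $R$ and $B$. Base change to the normalization of one such curve and resolve singularities. We may then assume that there is a zero section with rational image.

Consider the curves $Z_R$ on this new surface. Their normalizations have gonality at most $\deg\mu$. If the generic point of $Z_R$ is a torsion point of order $n$, then the normalization of $Z_R$ dominates $X_1(n)$, because $j$ is nonconstant. So $X_1(n)$ also has gonality at most $\deg\mu$. By (3), only finitely many $Z_R$ are torsion.

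By (1), some $Z_R$ is therefore not torsion. Base change to its normalization gives a section of infinite order with rational image, and Proposition 2.1 applies.

Finally, let $A$ be an abelian surface and $\tilde A$ its blow-up at the 2-torsion points. The composite $H^2(\operatorname{Km}A,\mathbb Q)\to H^2(\tilde A,\mathbb Q)\to H^2(A,\mathbb Q)$ is a surjection of Hodge structures. The regulator commutes with pullback and pushforward, so the result for $A$ follows from that for its Kummer surface. ∎

## 3. Proof of Theorem C

From now on $\mathcal O=\mathcal O_K$, with uniformizer $\varpi$ and residue field $\mathbb F=\mathbb F_q$. Let $\mathcal X\subset\mathbb P^M_{\mathcal O}$ be a regular model of $X$, and let $d=\dim X\geq1$. The reduced special fibre $Y$ is a Cartier divisor on $\mathcal X$. Let $\mathcal I$ be its ideal.

**Step 0: a projection.** A general linear projection $Y_{\bar{\mathbb F}}\to\mathbb P^d$ is finite and generically étale on every component. Such projections exist over $\mathbb F_{q^r}$ for all large $r$. If the theorem holds over the unramified extensions of degrees $r$ and $r+1$, then it holds over $K$, because every class $z=(r+1)z-rz$ is a difference of pushforwards. So we may assume that such a projection exists over $\mathbb F$.

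Lifting its linear forms gives a finite morphism $t:\mathcal X\to\mathbb P^d_{\mathcal O}$, say of degree $N$. Both $t$ and $Y\to\mathbb P^d_{\mathbb F}$ are flat, since their sources are Cohen–Macaulay and equidimensional and their targets are regular. The components of the special fibre have multiplicity at most $N$, so
$$\mathcal I^N\subset\varpi\mathcal O_{\mathcal X}.$$

Let $\mathfrak D\subset\mathbb P^d_{\mathbb F}$ be the sum of the discriminant divisor of $Y\to\mathbb P^d_{\mathbb F}$ and the hyperplane at infinity. Put $b=\deg\mathfrak D$. Fix $a\ge0$ such that $t_*(\mathcal I^j/\mathcal I^{j+1})(a)$ is globally generated for $1\le j\le N$.

Call a closed point of $X$ *good* if it specializes outside $t^{-1}(\mathfrak D)$. We use the moving lemma of Gabber, Liu and Lorenzini [GLL, Theorem 2.3]. On a regular flat projective $\mathcal O$-scheme, the closure of a closed point of the generic fibre is rationally equivalent to a cycle disjoint from any given nowhere dense closed subset of the special fibre. Hence good points generate $CH_0(X)$.

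**Claim.** *Let $x$ be a good point of degree $n$, and let $r$ be the least integer with $q^{r/2}>(6Nb+a)n$. Then $[x]$ is an integral combination of good points of degree at most $N^2(r+1)$.*

Since $N^2(r+1)=O(\log n)$, the Claim implies the theorem by induction on $n$.

**Step 1: a curve through $x$.** Let $L=K(x)$ and write $\mathcal O_L=\mathcal O[\alpha]$. Since $x$ is good,
$$t(x)=(1:g_1(\alpha):\dots:g_d(\alpha))$$
for polynomials $g_i$ over $\mathcal O$ of degree less than $n$. Add the minimal polynomial of $\alpha$ to $g_1$, making it monic of degree $n$. The $g_i$ then define a morphism $\gamma:\mathbb P^1_{\mathcal O}\to\mathbb P^d_{\mathcal O}$ with $\gamma^*\mathcal O(1)=\mathcal O(n)$. Put
$$\mathcal C=\mathcal X\times_{\mathbb P^d}\mathbb P^1,\qquad \Gamma=Y\times_{\mathbb P^d}\mathbb P^1\subset\mathcal C .$$
The projection $\rho:\mathcal C\to\mathbb P^1_{\mathcal O}$ is finite and flat of degree $N$. The ideal of $\Gamma$ is $J=\mathcal I\mathcal O_{\mathcal C}$.

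The pullback $\mathfrak d=\gamma^*\mathfrak D$ misses the reduction of $\alpha$, so it is a divisor of degree $bn$ on $\mathbb P^1_{\mathbb F}$. Let $W$ be its complement, and let $\Gamma^\circ\subset\Gamma$ be the preimage of $W$. The curve $\Gamma$ is finite and flat over $\mathbb P^1_{\mathbb F}$ and étale over $W$. In particular it is reduced.

At a closed point of $\Gamma^\circ$, the two-dimensional scheme $\mathcal C$ contains the regular curve $\Gamma$, cut out by one equation $s$. So $\mathcal C$ is regular there, and $\varpi=(\text{unit})\cdot s^m$ with $m\le N$.

Let $\kappa:\operatorname{Pic}\mathcal C\to CH_0(X)$ send $\mathcal L$ to the pushforward of $c_1(\mathcal L)\cap[\mathcal C_K]$. The pair $(x,\alpha)$ embeds $Z=\operatorname{Spec}\mathcal O_L$ in $\mathcal C$, with closed point $z\in\Gamma^\circ$. Thus $Z$ is a Cartier divisor, and $\kappa(Z)=[x]$.

Call an effective Cartier divisor $E\subset\mathcal C$ *small* if $E\cap\Gamma$ is a reduced finite subscheme of $\Gamma^\circ$ whose points have degree at most $N(r+1)$ over $\mathbb F$. Such an $E$ is finite over the henselian ring $\mathcal O$. Its connected component at a point $y$ is flat of rank $m\deg y$. Hence $\kappa(E)$ is a sum of good points of degree at most $N^2(r+1)$.

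It therefore suffices to show that $\mathcal O(Z)$ lies in the subgroup of $\operatorname{Pic}\mathcal C$ generated by small divisors.

**Step 2: the reduced special fibre.** Let $\tilde\Gamma$ be the normalization of the component of $\Gamma$ through $z$. Let $g$ be its genus and $\mathbb F_{q_1}$ its field of constants, so $[\mathbb F_{q_1}:\mathbb F]\le N$. Let $\mathfrak c$ be the pullback of $\mathfrak d$ to $\tilde\Gamma$. The discriminant of $\tilde\Gamma\to\mathbb P^1_{\mathbb F}$ is at most $\mathfrak d$, so
$$2g-2\le bn,\qquad\deg\mathfrak c\le Nbn .$$

The discriminant of $\Gamma$ multiplies its normalization into $\mathcal O_\Gamma$. So a function on $\tilde\Gamma$ congruent to 1 modulo $\mathfrak c$, extended by 1 on the other components, is a unit of $\Gamma$ along $\Gamma\setminus\Gamma^\circ$. This gives a homomorphism $\operatorname{Cl}_{\mathfrak c}(\tilde\Gamma)\to\operatorname{Pic}\Gamma$ from the ray class group, which is finitely generated.

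We show that $\operatorname{Cl}_{\mathfrak c}(\tilde\Gamma)$ is generated by the points outside $\mathfrak c$ of degree at most $r+1$ over $\mathbb F_{q_1}$. Let $\chi$ be a character of finite order that is trivial on these points. For $\nu=r,r+1$, the sum
$$S_\nu=\sum_{y\notin\mathfrak c,\ \deg y\mid\nu}\deg(y)\,\chi(y)^{\nu/\deg y}$$
equals the number of $\mathbb F_{q_1^\nu}$-points outside $\mathfrak c$. By Weil's bound,
$$S_\nu\geq q_1^\nu-2g\,q_1^{\nu/2}-\deg\mathfrak c>0 .$$
If $\chi$ were nontrivial on classes of degree zero, Weil's Riemann hypothesis for ray class $L$-functions [Ro, Ch. 9] would give
$$|S_\nu|\le(2g-2+\deg\mathfrak c)\,q_1^{\nu/2}.$$
Then $q_1^{\nu/2}\le4g-2+2\deg\mathfrak c\le6Nbn$, contrary to the choice of $r$. So $\chi=\zeta^{\deg}$ for some $\zeta$. Evaluating $S_\nu$ again gives $\zeta^r=\zeta^{r+1}=1$, so $\chi=1$, as required.

Thus $\mathcal O(Z)|_\Gamma$, which is a multiple of $z$, is a combination of points of $\Gamma^\circ$ of degree at most $N(r+1)$ over $\mathbb F$. Each such point lifts to a small divisor: lift a local parameter, and take the component of its zero scheme through that point, which is finite over $\mathcal O$ because $\mathcal O$ is henselian. After subtracting small divisors from $Z$, we are left with a line bundle $\mathcal L$ on $\mathcal C$ that is trivial on $\Gamma$.

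**Step 3: line bundles trivial on $\Gamma$.** Let $\delta\subset W$ be the reduced divisor of all points of degree dividing $r$. Then $\deg\delta\ge q^r-bn\ge an$. Lift $\delta$ to a relative divisor on $\mathbb P^1_{\mathcal O}$, and let $\Delta$ be its preimage under $\rho$. The divisor $\Delta$ is small.

For $1\le j\le N$, the sheaf $\rho_*(J^j/J^{j+1})$ is a quotient of $\gamma^*t_*(\mathcal I^j/\mathcal I^{j+1})$, and hence of a sum of copies of $\mathcal O_{\mathbb P^1_{\mathbb F}}(-an)$. Since $J^j/J^{j+1}$ is an $\mathcal O_\Gamma$-module and $\mathcal L|_\Gamma$ is trivial,
$$H^1\big(\mathcal C,\,(J^j/J^{j+1})\otimes\mathcal L(\Delta)\big)=0 .$$
The same vanishing follows for $J/J^{N+1}$. Now $J^{N+1}\subset\varpi J$, and $H^1$ is right exact on coherent sheaves on $\mathcal C$. So $H^1(J\otimes\mathcal L(\Delta))/\varpi=0$, and Nakayama's lemma gives $H^1(J\otimes\mathcal L(\Delta))=0$.

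The section of $\mathcal L(\Delta)|_\Gamma\cong\mathcal O(\Delta)|_\Gamma$ with zero scheme $\Delta\cap\Gamma$ therefore lifts to $\mathcal C$. The zero scheme $\Delta'$ of a lift satisfies $\Delta'\cap\Gamma=\Delta\cap\Gamma$. It is a Cartier divisor, since $\mathcal C$ is regular at these points, and it is small. Finally $\mathcal L\cong\mathcal O(\Delta'-\Delta)$. This proves the Claim and Theorem C. ∎

## 4. Homomorphisms to $\mathbb Z_p$

No model is needed in this section.

**Theorem 4.1.** *Let $X/K$ be smooth, projective and geometrically connected. Every homomorphism of abstract groups $\psi:A_0(X)\to\mathbb Z_p$ vanishes on $T(X)$.*

Write $\operatorname{Tr}=\operatorname{Tr}_{K/\mathbb Q_p}$. Let $\nu:C\to X$ be a morphism from a smooth projective connected curve with a rational point, and let $J$ be its Jacobian. Then $A_0(C)=J(K)$, and $\log:J(K)\to\operatorname{Lie}J$ has finite kernel and compact open image. Every homomorphism $\mathbb Z_p^m\to\mathbb Z_p$ is $\mathbb Z_p$-linear. So there is a unique $\eta_C\in H^0(C,\Omega^1)$ with
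$$\psi(\nu_*z)=\operatorname{Tr}\langle\eta_C,\log z\rangle\qquad(z\in A_0(C)).\tag{4}$$
In particular, for $c\in C(K)$ and $y\in C(K)$ near $c$,
$$\psi(\nu y-\nu c)=\operatorname{Tr}\int_c^y\eta_C,\tag{5}$$
where the integral is computed termwise in a local parameter. We will show that the $\eta_C$ come from a single regular form on $X$. We need the logarithm in families.

**Lemma 4.2.** *Let $\mathcal C\to S$ be a smooth projective family of geometrically connected curves of genus $g$ over a smooth $K$-variety, and let $c\in\mathcal C(K)$. For $(y,y')\in(\mathcal C\times_S\mathcal C)(K)$ near $(c,c)$, lying over $s\in S(K)$:*

*(i) $\log(y-y')\in\operatorname{Lie}J_s$ is a $K$-analytic function of $(y,y')$;*

*(ii) $y-y'\in pU$ for a subgroup $U\subset J_s(K)$ isomorphic to $\mathcal O^g$.*

*Proof.* Choose analytic coordinates $(s,w)$ on the relative Jacobian near the relevant origin, with zero section $w=0$. The group law is a convergent power series $w+w'+\cdots$. After rescaling $s$ and $w$, it is a commutative formal group law over $\mathcal O\langle s\rangle$. Its logarithm converges jointly in $(s,w)$ for $w\in p^2\mathcal O^g$. For each $s$ and each $j\ge2$, it identifies the subgroup $\{w\in p^j\mathcal O^g\}$ with the additive group $p^j\mathcal O^g$. The difference map to the relative Jacobian is a morphism sending $(c,c)$ to the origin. Both assertions follow. ∎

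*Proof of Theorem 4.1.* Fix $z\in T(X)$. For curves $T(X)=0$. If $\dim X>2$, then $z$ is supported on a smooth complete intersection surface, which has the same Albanese variety by the Lefschetz theorem. So assume that $X$ is a surface. We may replace $K$ by a finite extension and $\psi$ by its composite with the pushforward, since this multiplies $\psi(z)$ by a nonzero integer. So assume that $X(K)$ is nonempty, hence Zariski dense.

Choose a pencil of hyperplane sections $C_s$ with smooth general member. Choose $x\in X(K)$ outside its base locus, on a smooth member $C_0$. Complete $s$ to a system of local parameters $(s,u)$ in $\mathcal O_{X,x}$. These identify a neighbourhood of $x$ in $X(K)$ with $V\times V$, for a small disc $V\subset K$. Put $\Psi(y)=\psi(y-x)$.

**Step 1: $\Psi$ is $\mathbb Q_p$-analytic near $x$.** Trivialize the bundle $\operatorname{Lie}J_s$ near $s=0$. By Lemma 4.2(i), after shrinking $V$,
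$$\ell(s,u)=\log\big((s,u)-(s,0)\big)\in K^g$$
is analytic on $V\times V$. By (4), there are $\mathbb Q_p$-linear maps $\mu_s:K^g\to\mathbb Q_p$ with
$$\Psi(s,u)=\Psi(s,0)+\mu_s(\ell(s,u)).\tag{6}$$

The vectors $\ell(0,u)$, for $u\in V$, span $K^g$ over $\mathbb Q_p$. Otherwise $\operatorname{Tr}\int\eta$ would vanish on a disc for some nonzero regular form $\eta$ on $C_0$. This is impossible, because the image of a nonconstant $K$-analytic power series has nonempty interior.

Choose $u_i\in V$ such that the $\ell(0,u_i)$ form a $\mathbb Q_p$-basis. Then the $\ell(s,u_i)$ form a basis for all $s$ near 0. The loci $u=0$ and $u=u_i$ are algebraic curves with local parameter $s$. By (5), the functions $\Psi(s,0)$ and $\Psi(s,u_i)$ are $\mathbb Q_p$-analytic near $s=0$. Solving (6) at the points $u_i$ by Cramer's rule shows that $\mu_s$ is $\mathbb Q_p$-analytic in $s$. Now (6) proves the assertion.

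**Step 2: a formal primitive.** Let $\Psi_j:K^2\to\mathbb Q_p$ be the homogeneous Taylor component of $\Psi$ of degree $j\geq1$. It is uniquely a polynomial over $\overline{\mathbb Q}_p$ in the functions $\sigma(s),\sigma(u)$, where $\sigma$ runs over the embeddings $K\to\overline{\mathbb Q}_p$.

For nonzero $v\in K^2$, the germ $c\mapsto cv$ is a germ of a smooth algebraic curve on $X$. So (5) gives
$$\Psi_j(cv)=\sum_\sigma\sigma(e)\,\sigma(c)^j$$
for some $e\in K$ depending on $v$. Distinct monomials in the $\sigma(c)$ are linearly independent functions on $K$. Hence every multihomogeneous component of $\Psi_j$ involving two different embeddings vanishes. By Galois invariance, $\Psi_j=\operatorname{Tr}\circ F_j$ for a homogeneous polynomial $F_j\in K[s,u]$.

Put $F=\sum_jF_j\in\widehat{\mathcal O}_{X,x}$. Comparing Taylor series in (5) shows that
$$dF|_C=\eta_C\quad\text{formally at }x\tag{7}$$
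for every smooth projective connected curve $C\subset X$ through $x$.

**Step 3: $dF$ is a rational form.** Take a general pencil of quadric sections through $x$. Its parameter is $h=v_2/v_1$, where $v_1,v_2$ are local parameters at $x$. The substitution $v_2=hv_1$ embeds both $\widehat{\mathcal O}_{X,x}$ and $K(X)$ compatibly in $K(h)((v_1))$. This field is the completion at the base point $x$ of the function field of the generic member.

Let $a_1dv_1,\dots,a_mdv_1$, with $a_i\in K(X)$, be a $K(h)$-basis of the regular forms on the generic member. For all but finitely many $h_0\in K$, their expansions specialize to those of a basis on the smooth member $h=h_0$. Put
$$G=\frac{\partial}{\partial v_1}F(v_1,hv_1)\in K[h][[v_1]].$$
By (7), the specialization of $G$ at each such $h_0$ lies in the span of the specializations of the $a_i$. So every minor of size $m+1$ of the coefficient matrix of $(G,a_1,\dots,a_m)$ is a rational function of $h$ with infinitely many zeros. All these minors vanish, and therefore
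$$G\in\sum_iK(h)\,a_i\subset K(X).$$

Thus $dF$ takes a rational value on the rational vector field $\partial_{v_1}+h\,\partial_{v_2}$, which is tangent to the pencil. Two general pencils have algebraically independent parameters, so they give two generically independent vector fields. Hence $dF$ is the expansion of a rational 1-form $\eta$ on $X$, regular at $x$. By (7), $\eta|_C=\eta_C$ for every smooth projective connected curve $C\subset X$ through $x$.

**Step 4: $\eta$ is regular.** Suppose that $\eta$ has a pole along a prime divisor. At a general closed point $y$ of this divisor, write $\eta=f^{-e}\eta_0$. Here $f$ is a local equation, $e\geq1$, and $\eta_0$ is regular and nonzero at $y$. Choose a tangent vector at $y$ on which neither $df$ nor $\eta_0$ vanishes. By Bertini's theorem, there is a smooth ample curve $C$ through $x$ and $y$ with this tangent direction. Then $\eta|_C$ has a pole, whereas $\eta_C$ is regular. This is a contradiction.

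So $\eta$ is the pullback of an invariant form $\eta_A$ on $\operatorname{Alb}_X$. Represent $z$ by a divisor on a smooth ample curve $C$ through $x$. By (4) and the functoriality of the logarithm,
$$\psi(z)=\operatorname{Tr}\langle\eta|_C,\log z\rangle=\operatorname{Tr}\langle\eta_A,\log\operatorname{alb}(z)\rangle=0.\qquad∎$$

**Corollary 4.3.** $\operatorname{Hom}(T(X),\mathbb Z_p)=0$.

*Proof.* The Jacobian $J$ of a smooth complete intersection curve $C$ surjects onto $\operatorname{Alb}_X$, and $A_0(C)$ has finite index in $J(K)$. By Poincaré reducibility, there is a homomorphism $\sigma:\operatorname{Alb}_X(K)\to A_0(X)$ with $\operatorname{alb}\circ\sigma=m$ for some $m\geq1$. The map $z\mapsto mz-\sigma(\operatorname{alb}z)$ sends $A_0(X)$ to $T(X)$ and is multiplication by $m$ on $T(X)$. So $m$ times any homomorphism $T(X)\to\mathbb Z_p$ extends to $A_0(X)$. Apply Theorem 4.1. ∎

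## 5. Proof of Theorem B and Corollary D

Let $U\subset A_0(X)$ be the subgroup generated by the images of all homomorphisms $\mathbb Z_p\to A_0(X)$. It is divisible by every integer prime to $p$.

**Lemma 5.1.** *For every finite extension $L/K$, the map $X(L)\to CH_0(X)/pU$ is locally constant.*

*Proof.* By pushforward we may assume that $L=K$. Let $x\in X(K)$. Choose general hyperplane sections $s_1,\dots,s_d$ through $x$, and a section $s_0$ not through $x$. The functions $s_i/s_0$ are local coordinates at $x$. For each $i$, the curves $\{s_j=c_js_0 \text{ for } j\ne i\}$ form a smooth family of geometrically connected curves near $c=0$. Join $x$ to a nearby point by changing one coordinate at a time. By Lemma 4.2(ii), each of the $d$ differences lies in $pU$. ∎

**The case of a regular model.** The field $K$ has finitely many extensions of each degree, and each $X(L)$ is compact. By Theorem C and Lemma 5.1, the group $CH_0(X)/pU$ is finitely generated.

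Every cycle of degree zero lies on a smooth geometrically connected curve $C$, and $A_0(C)$ has a subgroup of finite index isomorphic to some $\mathbb Z_p^m$. So $A_0(X)/pU$ is torsion, and hence finite. It follows that $A_0(X)/p$ is finite, and that $|A_0(X)/n|$ is bounded for $n$ prime to $p$.

Write $T=T(X)$, and let $I\subset\operatorname{Alb}_X(K)$ be the image of $A_0(X)$. The torsion subgroup of $I$ is finite. The exact sequence
$$I[n]\to T/n\to A_0(X)/n$$
shows that $T/p$ is finite, and that $|T/n|$ is bounded for $n$ prime to $p$.

Hence $\varprojlim T/p^r$ is a finitely generated $\mathbb Z_p$-module in which $T$ has dense image. By Corollary 4.3 it has rank zero, so it is finite. Therefore $|T/n|$ is bounded over all $n\geq1$.

Choose $n_0$ for which $|T/n_0|$ is maximal. Then $nn_0T=n_0T$ for every $n$. So $n_0T$ is a divisible subgroup of finite index. Divisible subgroups are direct summands, which proves the theorem in this case.

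**The general case.** By de Jong's theorem [dJ, Theorem 6.5], there are a finite extension $K'/K$, a smooth projective geometrically connected variety $X'/K'$ with a regular model, and a generically finite surjection $f:X'\to X$. Let $e$ be its degree. The maps $f^*$ and $f_*$ on zero-cycles preserve Albanese kernels, and $f_*f^*=e$.

Choose $n_0$ with $n_0T(X')$ divisible. Then $n_0e\,T(X)$ lies in the divisible group $f_*(n_0T(X'))$. Thus $T(X)=D\oplus F$, where $D$ is the maximal divisible subgroup and $F$ is killed by $n=n_0e$.

**Surfaces.** By the theorems of Bloch–Ogus and Merkurjev–Suslin, $CH^2(X)[n]$ is a subquotient of $H^3_{\text{ét}}(X,\mu_n^{\otimes2})$ (see [CSS]). This cohomology group is finite over a $p$-adic field. For a surface we have $F\subset CH^2(X)[n]$, so $F$ is finite. This proves Theorem B. ∎

*Proof of Corollary D.* By the proof of Corollary 4.3, the group $I$ contains $m\operatorname{Alb}_X(K)$. So $I$ is the sum of a finite group and $\mathbb Z_p^{[K:\mathbb Q_p]\dim\operatorname{Alb}_X}$. The group $A_0(X)/D$ is an extension of $I$ by the finite group $F$. A finite torsion subgroup of an abelian group is a direct summand, so the stated decomposition follows.

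If $X$ is geometrically rationally connected, then $A_0(X)$ has finite exponent [CT3, Proposition 11]. The decomposition then shows that it is finite. ∎

## References

[Ab] D. Abramovich, *A linear lower bound on the gonality of modular curves*, Internat. Math. Res. Notices (1996), no. 20.

[AS] M. Asakura, S. Saito, *Surfaces over a p-adic field with infinite torsion in the Chow group of 0-cycles*, Algebra Number Theory 1 (2007).

[Be] A. Beilinson, *Higher regulators and values of L-functions*, J. Soviet Math. 30 (1985).

[CG] X. Chen, F. Gounelas, *Curves of maximal moduli on K3 surfaces*, Forum Math. Sigma 10 (2022).

[CGL] X. Chen, F. Gounelas, C. Liedtke, *Curves on K3 surfaces*, Duke Math. J. 171 (2022).

[CL] X. Chen, J. D. Lewis, *The Hodge-𝒟-conjecture for K3 and Abelian surfaces*, J. Algebraic Geom. 14 (2005).

[CSS] J.-L. Colliot-Thélène, J.-J. Sansuc, C. Soulé, *Torsion dans le groupe de Chow de codimension deux*, Duke Math. J. 50 (1983).

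[CT1] J.-L. Colliot-Thélène, *L'arithmétique du groupe de Chow des zéro-cycles*, J. Théor. Nombres Bordeaux 7 (1995).

[CT2] J.-L. Colliot-Thélène, *Groupe de Chow des zéro-cycles sur les variétés p-adiques*, Séminaire Bourbaki, arXiv:1004.1371.

[CT3] J.-L. Colliot-Thélène, *Un théorème de finitude pour le groupe de Chow des zéro-cycles d'un groupe algébrique linéaire sur un corps p-adique*, Invent. Math. 159 (2005).

[De] P. Deligne, *Finitude de l'extension de ℚ engendrée par des traces de Frobenius, en caractéristique finie*, Mosc. Math. J. 12 (2012).

[dJ] A. J. de Jong, *Smoothness, semi-stability and alterations*, Publ. Math. IHÉS 83 (1996).

[GLL] O. Gabber, Q. Liu, D. Lorenzini, *The index of an algebraic variety*, Invent. Math. 192 (2013).

[GR] E. Gazaki, J. Rathore, *Zero-cycles on quasi-projective surfaces over p-adic fields*, arXiv:2507.20076.

[MS] S. Müller-Stach, *Constructing indecomposable motivic cohomology classes on algebraic surfaces*, J. Algebraic Geom. 6 (1997).

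[MSS] S. Müller-Stach, S. Saito, *On K₁ and K₂ of algebraic surfaces*, with an appendix by A. Collino, K-Theory 30 (2003).

[Ro] M. Rosen, *Number Theory in Function Fields*, Springer, 2002.

[RS] W. Raskind, M. Spiess, *Milnor K-groups and zero-cycles on products of curves over p-adic fields*, Compositio Math. 121 (2000).

[SS] S. Saito, K. Sato, *A finiteness theorem for zero-cycles over p-adic fields*, Ann. of Math. 172 (2010).
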